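\documentclass[twoside,a4paper]{amsart}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\usepackage[cmtip,all]{xy}

\newtheorem{thm}[equation]{Theorem}
\newtheorem{cor}[equation]{Corollary}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{prop}[equation]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[equation]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[equation]{Remark}
\numberwithin{equation}{section}

\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\To}{\longrightarrow}
\newcommand{\Tor}{\operatorname{Tor}}
\newcommand{\sk}{\operatorname{sk}}

\begin{document}

\title{The generation of stable homotopy by short Toda brackets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
By a theorem of J.~Cohen, the $p$-primary stable homotopy groups of spheres are generated under matric Toda brackets by the elements of Hopf invariant one. His argument bounds the length of the brackets linearly in the degree. We show that, for large $n$, length $(\log n)^{8\log\log n}$ is enough in all degrees $\leq n$. The same bound holds for the kernel of the mod $p$ Hurewicz homomorphism of every connective spectrum, and in this generality there is a lower bound of order $(\log n)^3$. As an application, $Sq^{2^j}$ acts non-trivially on a spectrum built from $j^{8\log j}$ wedges of spheres, for all large $j$.
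\end{abstract}

\maketitle
\begin{footnotesize}
\tableofcontents
\end{footnotesize}

\section*{Introduction}

The homotopy groups of a ring spectrum $R$ carry operations of every order. Products have order $1$, triple Toda brackets have order $2$, and $(k+1)$-fold Toda brackets have order $k$. Baues and Muro \cite{BM} assemble the operations of order $\leq 2$ into an algebraic object $\pi_{*,*}R$, and they find generators of this object in low degrees for the $3$-local sphere spectrum. It is natural to ask how much of $\pi_*R$ can be reached by operations of a given order.

If all orders are allowed the answer is classical. Cohen \cite{Cohen} proved that the $p$-local stable stems are generated under matric Toda brackets by $2,\eta,\nu,\sigma$ if $p=2$, and by $p,\alpha_1$ if $p$ is odd. His brackets come from filtrations by skeleta, so the resulting bound for the order in degree $n$ is linear in $n$. We know of no sublinear bound in the literature. In this paper we show that at any fixed prime, and for $n$ large, order
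$$\kappa(n)=\left\lfloor(\log n)^{8\log\log n}\right\rfloor$$
is enough (Theorem \ref{sphere}). Thus the operations of order $k$ generate the stable stems in a range of degrees which grows faster than any power of $k$.

This is a special case of a result on arbitrary connective spectra. Every homotopy class of degree $\leq n$ with trivial mod $p$ Hurewicz image decomposes as a Toda bracket of order $\kappa(n)$ (Theorem \ref{general}). In particular the bound is the same for all connective ring spectra. In this generality the order has to be at least a constant multiple of $(\log n)^3$ (Theorem \ref{lower}).

These theorems follow from an estimate for the Eilenberg--Mac Lane spectrum (Theorem \ref{main}). It says that every mod $p$ homology class of degree $\leq n$ in a connective spectrum is carried by a complex built from fewer than $\kappa(n)$ wedges of spheres. The coefficients matter here. For integral homology classes one needs at least a constant multiple of $n/\log n$ wedges (Proposition \ref{integral}).

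The number of wedges of spheres needed to build a spectrum, up to retracts, is the \emph{length} studied by Christensen \cite{Chr}. He related it to the Hopf and Kervaire invariant problems, and gave an upper bound for the length of $\mathbb{R}P^n$ which is linear in $n$. After the theorem of Hill, Hopkins and Ravenel \cite{HHR}, Miller \cite[1.3]{Miller} raised the question of the minimal length of a spectrum in which $Sq^{2^j}$ is non-zero. Projective spaces give a bound which is exponential in $j$. We obtain the bound $j^{8\log j}$ (Corollary \ref{squares}). We also show that the K\"unneth spectral sequence which computes $H_*(Y;\F_p)$ from the $\pi_*S$-module $\pi_*Y$ has no differentials longer than $\kappa(n)$ in degrees $\leq n$ (Corollary \ref{kunneth}).

We do not determine the exact rate of growth. Moreover, our lower bound does not apply to the sphere spectrum itself, nor to a single operation $Sq^{2^j}$. In these two cases we do not know whether a constant bound is possible.

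The proof is a recursion which passes from degree $n$ to degree about $n^{2/3}$ at the cost of a factor $(\log n)^3$. It has two classical ingredients. The first is that the stable derived functors, in the sense of Dold and Puppe \cite{DP}, of the homology of an elementary abelian $p$-group vanish except in the degrees $p^i$ and $2p^i$. This sparseness also underlies Breen's work on extensions of the additive group \cite{Breen}. We use it to produce maps which have very high Adams filtration outside a few narrow bands of dimensions. The second ingredient is Mitchell's construction of spectra with $A(d)$-free cohomology \cite{Mitchell}. As in \cite{HS}, the vanishing lines of such spectra dispose of maps of high Adams filtration. What is left are the bands, and to these we apply the estimate in a lower degree.

The results are stated in Sections \ref{s1} and \ref{s3}, and the elementary properties of length are in Section \ref{s2}. The two ingredients are treated in Sections \ref{s4} and \ref{s5}. The last two sections contain the proofs of the theorems.

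\section{Higher Toda brackets in spectra and ring spectra}\label{s1}

We fix a prime $p$. All spectra, spheres and cells are $p$-local, and $S=S^0$ is the sphere spectrum. We write $H=H\F_p$, and $H_*$ and $H^*$ have coefficients in $\F_p$. A spectrum is \emph{$c$-connective} if its homotopy groups vanish in degrees $<c$, and \emph{connective} if it is $0$-connective. It has \emph{finite type} if it is bounded below and its homotopy groups are finitely generated $\Z_{(p)}$-modules. A spectrum of finite type has a \emph{minimal} CW structure, that is, one whose mod $p$ cellular differential is zero. The $n$-skeleton of a CW spectrum $X$ is denoted by $X^{(n)}$, and the Spanier--Whitehead dual of a finite spectrum $X$ by $DX$. Logarithms without a subscript are natural. Constants, and the meaning of ``$n$ large'', depend only on $p$.

\begin{defn}
A \emph{$k$-layer complex} is a finite CW spectrum $P$ with subcomplexes
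$$*=P_0\subset P_1\subset\cdots\subset P_k=P$$
such that every cell of $P_i$ is attached to $P_{i-1}$. The quotient $P_i/P_{i-1}$ is then a finite wedge of spheres, possibly of different dimensions and possibly empty.
\end{defn}

Consider maps
\begin{equation}\label{fact}
S^n\stackrel{f}\To P\stackrel{g}\To Y
\end{equation}
where $P$ is a $k$-layer complex. They determine maps
\begin{align*}
a_0&\colon P_1\To Y,\\
a_i&\colon \Sigma^{-1}P_{i+1}/P_i\To P_i/P_{i-1},\qquad 0<i<k,\\
a_k&\colon S^n\To P_k/P_{k-1}.
\end{align*}
Here $a_0$ is a row with entries in $\pi_*Y$, and $a_1,\dots,a_k$ are matrices with entries in $\pi_*S$. The \emph{matric Toda bracket} $\langle a_0,\dots,a_k\rangle\subset\pi_nY$ is the set of all composites $gf$ which give rise to these matrices, compare \cite{Cohen,Sagave}. For $k=1$ it is a matrix product, and for $k=2$ it is the usual triple bracket, up to sign.

\begin{defn}\label{dec}
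Let $Y$ be a connective spectrum and $x\in\pi_nY$. A \emph{decomposition of order $k$} of $x$ is a factorization $x=gf$ as in \eqref{fact} such that
\begin{enumerate}
\item the cells of $P$ have dimensions in $[0,n]$, and those of $P_1$ have dimension $<n$;
\item $f$ is zero on $H_*$, that is, its degree on each $n$-cell is divisible by $p$.
\end{enumerate}
The decomposition is \emph{positive} if $P$ has no $0$-cells.
\end{defn}

These conditions exclude tautological brackets. By (1), the entries of $a_0$ have degree $<n$. In a positive decomposition the entries of all the matrices have degree $<n$. By (2), the class of $x$ modulo $p$ depends only on $f$ and on the restriction of $g$ to $P^{(n-1)}$.

\begin{thm}\label{general}
Let $n$ be large, let $Y$ be any connective spectrum, and let $x\in\pi_iY$ with $i\leq n$. Then $x$ has a decomposition of order $\kappa(n)$ if and only if its Hurewicz image in $H_iY$ is zero. If $Y$ is $1$-connective, the decomposition can be chosen positive.
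\end{thm}

\begin{thm}\label{sphere}
Let $n$ be large and $0<i\leq n$. Assume that $i\neq1,3,7$ if $p=2$, and that $i\neq 2p-3$ if $p$ is odd. Then every element of $\pi_iS$ has a positive decomposition of order $\kappa(n)$.
\end{thm}

The excluded groups are cyclic, generated by $\eta,\nu,\sigma$ and $\alpha_1$. Hence, by induction on the degree, the operations of order $\kappa(n)$ generate $\pi_*S$ in degrees $\leq n$ from these elements and $\pi_0S$.

\begin{thm}\label{lower}
There is a constant $c>0$ with the following property. For every large $n$ there exist a finite connective spectrum $Y$ and an element of $\pi_nY$ with trivial image in $H_nY$ which has no decomposition of order $\leq c(\log n)^3$.
\end{thm}

These three theorems are proved in Section \ref{s7}.

\begin{rem}
If $Y=R$ is a ring spectrum, then \eqref{fact} extends to maps of right $R$-modules $\Sigma^nR\to P\wedge R\to R$, and $P\wedge R$ is filtered with free quotients. So a decomposition of $x\in\pi_nR$ exhibits $x$ as a matric Toda bracket in the ring $\pi_*R$. The first matrix has entries of degree $<n$, and the others come from $\pi_*S$ through the unit. In order $2$ such brackets are computed by the secondary algebra $\pi_{*,*}R$ of \cite{BM}.
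\end{rem}

\section{The length of a map}\label{s2}

We first list some properties of $k$-layer complexes. By cellular approximation, a spectrum which is an iterated extension of $k$ finite wedges of spheres is equivalent to a $k$-layer complex. In particular this holds for the dual of a $k$-layer complex. Likewise, an extension of a $k$-layer complex by an $l$-layer complex is equivalent to a $(k+l)$-layer complex, and so is their smash product. If $P$ is a $k$-layer complex then so are $P^{(n)}$ and $P/P^{(n)}$.

\begin{defn}
Let $\varphi\colon W\to Y$ be a map in the stable homotopy category with $W$ finite. The \emph{length} $\ell(\varphi)$ is the least $k$ such that $\varphi$ factors through a $k$-layer complex.
\end{defn}

The zero map has length $0$. Length is invariant under suspension, and it does not increase under composition with a map on either side. Taking wedges and smash products of factorizations we see that
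\begin{equation}\label{sumsmash}
\ell(\varphi+\varphi')\leq\max\{\ell(\varphi),\ell(\varphi')\},\qquad
\ell(\varphi\wedge\psi)\leq\ell(\varphi)+\ell(\psi).
\end{equation}

A \emph{ghost} is a map which is zero on homotopy groups. By induction on $k$, a map of length $\leq k$ becomes zero when it is followed by $k$ ghosts, see \cite[Section 3]{Chr}.

\begin{lem}\label{range}
Let $\varphi\colon W\to Y$ be a map with $W$ finite of dimension $\leq n$, and let $v\colon Y\to Y'$ have an $(n+2)$-connective cofiber. Then $\ell(v\varphi)=\ell(\varphi)$.
\end{lem}

\begin{proof}
Factor $v\varphi$ as $W\stackrel{\alpha}\to P\stackrel{\beta}\to Y'$ with $P$ a $k$-layer complex. Replacing $P$ by $P^{(n)}$ we may assume that $\dim P\leq n$. The map $v_*\colon[Z,Y]\to[Z,Y']$ is bijective whenever $\dim Z\leq n$. Hence $\beta=v\beta'$ for some $\beta'$, and $\beta'\alpha=\varphi$.
\end{proof}

\begin{lem}\label{extension}
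Consider a homotopy commutative diagram of finite spectra whose rows are cofiber sequences,
$$\xymatrix@R=16pt{U_0\ar[r]\ar[d]&X_0\ar[r]\ar[d]&W_0\ar[d]^{\varphi}\\
U_1\ar[r]\ar[d]_{\psi}&X_1\ar[r]\ar[d]&W_1\ar[d]\\
U_2\ar[r]&X_2\ar[r]&W_2.}$$
Then the composite $X_0\to X_2$ has length at most $\ell(\varphi)+\ell(\psi)$.
\end{lem}

\begin{proof}
Factor $\varphi$ through a $k$-layer complex $P$ and $\psi$ through an $l$-layer complex $Q$. Let $X'$ be the homotopy pull-back of $X_1\to W_1\leftarrow P$. Then $X_0\to X_1$ factors through $X'$, and there is a cofiber sequence $U_1\to X'\to P$. Let $X''$ be the homotopy push-out of $Q\leftarrow U_1\to X'$. The maps $Q\to U_2\to X_2$ and $X'\to X_1\to X_2$ agree on $U_1$, so $X'\to X_2$ factors through $X''$. Finally, there is a cofiber sequence $Q\to X''\to P$.
\end{proof}

\section{Homology classes and Steenrod operations}\label{s3}

Give $H$ a minimal CW structure whose $0$-skeleton is the unit $S\to H$, and set
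$$\lambda(n)=\ell(H^{(n)}\To H),\qquad n\geq0.$$
This is a non-decreasing function with $1\leq\lambda(n)\leq n+1$. For real $x\geq0$ we put $\lambda(x)=\lambda(\lfloor x\rfloor)$.

\begin{prop}\label{dual}
The following statements are equivalent.
\begin{enumerate}
\item $\lambda(n)\leq k$.
\item Every map $W\to H$ with $W$ finite of dimension $\leq n$ has length $\leq k$.
\item For every connective spectrum $Y$ and every $z\in H_nY$ there is a map from a $k$-layer complex to $Y$ whose image in homology contains $z$.
\item Statement (3) holds for finite $Y$.
\end{enumerate}
\end{prop}

\begin{proof}
Statements (1) and (2) are equivalent by cellular approximation. Statements (3) and (4) are equivalent because a homology class is carried by a finite subcomplex. The functor $W\mapsto Y=\Sigma^nDW$ exchanges finite spectra of dimension $\leq n$ with finite connective spectra. It preserves $k$-layer complexes and identifies $H^0W$ with $H_nY$. Hence (2) and (4) are equivalent.
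\end{proof}

The central result of the paper is the following estimate.

\begin{thm}\label{main}
We have
$$\limsup_{n\to\infty}\frac{\log\lambda(n)}{(\log\log n)^2}\leq\frac{3}{\log(3/2)}<8.$$
In particular $\lambda(n+1)+2\leq\kappa(n)$ for $n$ large.
\end{thm}

The proof is given in Section \ref{s6}.

\begin{cor}\label{squares}
Let $n$ be large. There exist a $\kappa(n)$-layer complex $P$ and a class $u\in H^0P$ such that $\theta u\neq0$ for every non-zero Steenrod operation $\theta$ of degree $\leq n$. In particular, for $p=2$ and $j$ large, $Sq^{2^j}$ is non-zero on a finite spectrum with at most $j^{8\log j}$ layers.
\end{cor}

\begin{proof}
Factor the inclusion of the skeleton as $H^{(n)}\to P\stackrel{u}\to H$. The composite is injective on cohomology in degrees $\leq n$.
\end{proof}

\begin{cor}\label{kunneth}
Let $n$ be large and let $Y$ be connective. Any composite of $\kappa(n)$ ghosts with source $Y$ is zero on $H_i$ for $i\leq n$. In the K\"unneth spectral sequence
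$$E^2_{s,t}=\Tor^{\pi_*S}_{s,t}(\pi_*Y,\F_p)\Longrightarrow H_{s+t}Y$$
and for $s+t\leq n$, the differential $d^r$ vanishes on $E^r_{s,t}$ if $r>\kappa(n)$, and $E^\infty_{s,t}=0$ if $s\geq\kappa(n)$.
\end{cor}

\begin{proof}
The first assertion follows from Proposition \ref{dual}(3). To construct the spectral sequence one sets $Y_s=Y$ for $s\leq0$ and chooses, for $s\geq 0$, cofiber sequences $Z_s\to Y_s\to Y_{s+1}$ in which $Z_s$ is a wedge of spheres of non-negative dimensions and the second map is a ghost. Then $E^1_{s,*}=H_*Z_s$. A class survives to $E^r$ if and only if its image in $H_*Y_s$ comes from $H_*Y_{s-r+1}$. The filtration of $H_*Y$ is given by $F_s=\ker(H_*Y\to H_*Y_{s+1})$. All $Y_s$ are connective, so the remaining assertions follow from the first one.
\end{proof}

We close this section with two lower bounds. The first uses products of Steenrod operations in the same way as \cite[Section 7]{Chr}.

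\begin{prop}\label{cube}
There is a constant $c>0$ such that $\lambda(n)\geq c(\log n)^3$ for all $n\geq 2$.
\end{prop}

\begin{proof}
A Steenrod operation of positive degree is a ghost $H\to\Sigma^iH$. So $\lambda(n)>k$ as soon as the $k$-th power of the augmentation ideal $I$ of the Steenrod algebra is non-zero in some degree $\leq n$.

By May \cite{May}, the graded algebra associated with the $I$-adic filtration is the enveloping algebra of a restricted Lie algebra. This Lie algebra has a basis which includes the Milnor elements $P^s_t$, $s\geq0$, $t\geq1$, with $P^s_t$ in filtration $t$. By the Poincar\'e--Birkhoff--Witt theorem the product of the $P^s_t$ with $s+t\leq b$ is non-zero. It lies in $I^k$ for
$$k=\sum_{t=1}^b t(b-t+1)=\binom{b+2}{3}.$$
Since $P^s_t$ has degree $\leq 2p^{s+t}$, the product has degree $\leq 4bp^b$. Thus $\lambda(4bp^b)>\binom{b+2}{3}$ for all $b\geq1$.
\end{proof}

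The second bound shows that Theorem \ref{main} has no analogue for integral homology.

\begin{prop}\label{integral}
For $n\geq1$ there is a map $\varphi\colon W\to H\Z_{(p)}$, with $W$ finite of dimension $\leq n$, such that
$$\ell(\varphi)\geq\frac{\lfloor n/(2p-2)\rfloor}{2+\log_pn}.$$
\end{prop}

\begin{proof}
Let $C=S^0\cup e^{2p-2}$ be the cone of $\eta$ if $p=2$ and of $\alpha_1$ if $p$ is odd. Put $m=\lfloor n/(2p-2)\rfloor$ and $W=C^{\wedge m}$, and let $\varphi$ have degree $1$ on the bottom cell. Suppose that $\varphi$ factors through a $k$-layer complex $P$. We may assume that $\dim P\leq n$.

Let $J$ be the fiber of a lift $ku\to\tau_{\geq2}ku$ of $\psi^{p+1}-1$. Its non-zero homotopy groups are $\pi_0J=\Z_{(p)}$ and $\pi_{2i-1}J=\Z_{(p)}/((p+1)^i-1)$ for $i\geq1$. Hence, for $e=2+\lfloor\log_pn\rfloor$, multiplication by $p^e$ is a ghost on $T=\tau_{\leq n}\Sigma\tau_{\geq1}J$, and $p^{ke}$ annihilates $[P,T]$. This group contains the obstruction to lifting a map $P\to H\Z_{(p)}$ to $J$. Therefore $p^{ke}\varphi$ lifts to $J$. We obtain a class in $K^0(W)$ which is fixed by $\psi^{p+1}$ and restricts to $p^{ke}$ on the bottom cell. Its Chern character is concentrated in degree $0$, so it is equal to $p^{ke}$.

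The attaching map of $C$ has complex $e$-invariant of order $p$, see \cite{JIV}. So $K^0(C)$ has a basis $u,v$ with $ch(u)=1+(a/p)x$ and $ch(v)=x$, where $x$ is the top class and $a$ is a unit. The rational class on $W$ with Chern character $p^{ke}$ is then $p^{ke}(u-(a/p)v)^{\otimes m}$. The coefficient of $v^{\otimes m}$ shows that $ke\geq m$.
\end{proof}

\section{Spectra with $A(d)$-free cohomology}\label{s4}

Let $A$ be the mod $p$ Steenrod algebra. For $d\geq0$ let $A(d)$ be the finite Hopf subalgebra generated by $Sq^1,\dots,Sq^{2^d}$ if $p=2$, and by $\beta,P^1,\dots,P^{p^{d-1}}$ if $p$ is odd. It coincides with $A$ in all degrees less than
$$e_d=2(p-1)p^d.$$
The following lemma is an elementary form of the vanishing theorem of \cite{AD}. We give the proof because we need an explicit range.

\begin{lem}\label{free}
Let $X$ be a connective spectrum of finite type such that $H^*X$ is free over $A(d)$.
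\begin{enumerate}
\item If $H^0X\neq0$, then every map $W\to H$ with $\dim W<e_d$ factors through $X$.
\item If $S^i\to X$ is a composite of $r$ maps which are zero on $H_*$, and $i<r(e_d-1)$, then it is zero.
\end{enumerate}
\end{lem}

\begin{proof}
An $A(d)$-basis of $H^*X$ defines a map $X\to K$ to a locally finite wedge of suspensions of $H$. On cohomology this map is the action
$$A\otimes_{A(d)}H^*X\To H^*X.$$
The action is surjective, and it is bijective in degrees $<e_d$. It splits over $A(d)$ and its source is $A(d)$-free, so its kernel is $A(d)$-free as well. Hence the fiber $X_1$ of $X\to K$ is an $(e_d-1)$-connective spectrum of finite type with $A(d)$-free cohomology.

In (1), $H$ is a summand of $K$. The obstruction to lifting $W\to H\to K$ to $X$ lies in $[W,\Sigma X_1]=0$.

For (2) we iterate the construction. This gives an Adams tower $\cdots\to X_2\to X_1\to X$ in which $X_r$ is $r(e_d-1)$-connective. The given map has Adams filtration $\geq r$, so it lifts to $X_r$.
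\end{proof}

We use two known families of such spectra.

\begin{thm}[{\cite{MP,Welcher,Mitchell}}]\label{steinberg}
For $k\geq1$ the spectrum $\Sigma^\infty B(\Z/p)^k$ has a wedge summand $L(k)$ whose cohomology is free over $A(k-1)$ and has its lowest non-zero group in degree $2(p^k-1)-k$.
\end{thm}

Here $L(k)=\Sigma^{-k}Sp^{p^k}(S)/Sp^{p^{k-1}}(S)$ is a quotient of symmetric powers of the sphere spectrum. The splitting is due to Mitchell and Priddy, and the freeness to Welcher and Mitchell.

\begin{thm}[{\cite{Mitchell}}]\label{mitchell}
For $d\geq0$ there is a finite spectrum $F_d$, with cells of dimensions in $[0,p^{2d+4}]$, such that $H^0F_d\neq0$ and $H^*F_d$ is free over $A(d)$.
\end{thm}

The bound on the dimension comes from Mitchell's construction. His complex is a stable summand of a homogeneous space $G/V$, where $V$ is an elementary abelian $p$-group of rank at most $d+2$ and $G$ is the unitary group of its regular representation, or the special orthogonal group if $p=2$. Thus $\dim G\leq p^{2d+4}$. We have desuspended the complex so that its bottom cell has dimension $0$. Any bound of the form $p^{O(d)}$ would serve below, at the price of a different constant in Theorem \ref{main}.

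\begin{cor}\label{gap}
Let $W$ and $W'$ be finite spectra with cells of dimensions in $[0,N]$, and let $\varphi\colon W\to W'$ be a composite of $r$ maps which are zero on $H_*$. Suppose that $N<r(e_d-1)$ and $w\geq p^{2d+4}$. Then for every $u\geq0$ the map
$$\varphi\wedge\mathrm{incl}\colon W\wedge H^{(u)}\To W'\wedge H^{(u+w)}$$
is zero.
\end{cor}

\begin{proof}
Choose $\varepsilon\colon S\to F_d$ and $z\colon F_d\to H$ such that $z\varepsilon$ is the unit. The spectrum $X=\Sigma^NDW\wedge W'\wedge F_d$ is finite and connective. Its cohomology is $A(d)$-free, since over a Hopf algebra the tensor product of a free module with any module is free. The map $\varphi\wedge\varepsilon\colon W\to W'\wedge F_d$ is adjoint to a map $S^N\to X$ which satisfies the hypotheses of Lemma \ref{free}(2). Hence $\varphi\wedge\varepsilon=0$.

The composite
$$F_d\wedge H^{(u)}\stackrel{z\wedge\mathrm{incl}}\To H\wedge H\To H$$
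has source of dimension $\leq u+w$, so it lifts to $H^{(u+w)}$. The restriction of this lift along $\varepsilon\wedge1$ becomes the inclusion after composing to $H$. Since $u<u+w$, it is already homotopic to the inclusion $H^{(u)}\to H^{(u+w)}$. Therefore $\varphi\wedge\mathrm{incl}$ factors through $\varphi\wedge\varepsilon\wedge1=0$.
\end{proof}

\section{The simplicial filtration of Eilenberg--Mac Lane spaces}\label{s5}

Let $B=\Sigma^\infty B\Z/p$, let $\iota\colon B\to\Sigma H$ be the fundamental class, and let
$$\mathcal{D}=\{p^i,\,2p^i\;;\;i\geq0\}.$$
The map $\iota$ is zero on $H_t$ for $t\notin\mathcal{D}$. In this section we factor $\iota$ into arbitrarily many maps, each of which is zero on homology in all degrees not close to $\mathcal{D}$. We start from a standard vanishing property of stable derived functors, compare \cite{DP,Breen}.

\begin{lem}\label{derived}
Let $V_\bullet$ be a simplicial finite-dimensional $\F_p$-vector space with $V_a=0$ for $a<j$. If $t\notin\mathcal{D}$, then the simplicial vector space $\tilde H_t(BV_\bullet)$ has trivial homotopy groups in degrees $<2j$.
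\end{lem}

\begin{proof}
Let $T_1$ and $T_2$ be functors on vector spaces with $T_1(0)=T_2(0)=0$. Then $T_1V_\bullet$ and $T_2V_\bullet$ vanish in degrees $<j$. By the Eilenberg--Zilber theorem, $\pi_a(T_1V_\bullet\otimes T_2V_\bullet)=0$ for $a<2j$. So it is enough to show that, for $t>0$ not in $\mathcal D$, the functor $V\mapsto H_t(BV)$ is a sum of retracts of such tensor products.

There are natural isomorphisms
$$H_t(BV)\cong\Gamma^tV\quad(p=2),\qquad
H_t(BV)\cong\bigoplus_{a+2b=t}\Lambda^aV\otimes\Gamma^bV\quad(p\text{ odd}).$$
The summands with $a,b>0$ are of the required form. Since $t\notin\mathcal{D}$, any other summand is $\Lambda^m$ or $\Gamma^m$ with $m$ not a power of $p$. Let $q<m$ be the largest power of $p$ dividing $m$. Comultiplication followed by multiplication,
$$\Gamma^m\To\Gamma^q\otimes\Gamma^{m-q}\To\Gamma^m,$$
is multiplication by $\binom{m}{q}$, which is prime to $p$. The same holds for $\Lambda^m$.
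\end{proof}

\begin{prop}\label{tower}
For every $s\geq0$ there are $1$-connective spectra $K_i$ of finite type and a factorization of $\iota$,
$$B=K_0\To K_1\To\cdots\To K_s\To\Sigma H,$$
such that every map $K_i\to K_{i+1}$ is zero on $H_t$ for all $t$ with $[t-s,t]\cap\mathcal{D}=\emptyset$.
\end{prop}

\begin{proof}
Put $j=s+1$, and let $V_\bullet$ be the reduced free simplicial $\F_p$-vector space on $\Delta^j/\partial\Delta^j$. Then $V_a=0$ for $a<j$ and $V_j=\F_p$. The realization of the simplicial space $BV_\bullet$ is an Eilenberg--Mac Lane space $K(\F_p,j+1)$. Let $\sk_a$ be its $a$-skeleton in the simplicial direction, and define
$$K_i=\Sigma^{-j}\Sigma^\infty\sk_{j+i}.$$
Since $\sk_j=\Sigma^jB\Z/p$, we have $K_0=B$. Each $V_a$ is finite and each $BV_a$ is connected, so $K_i$ is $1$-connective and of finite type.

The filtration by skeleta gives a spectral sequence converging to the reduced homology of $K(\F_p,j+1)$. The row $E^1_{*,m}$ is the normalized chain complex of $\tilde H_m(BV_\bullet)$. The only non-zero term of total degree $j+1$ is $E^1_{j,1}$, so $\sk_j\to K(\F_p,j+1)$ is surjective on $H_{j+1}$. Hence a suitable generator of $H^{j+1}K(\F_p,j+1)$ restricts to a map $K_s\to\Sigma H$ which extends $\iota$.

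Now let $i<s$, and consider the corresponding spectral sequence for $\sk_{j+i+1}$. In the columns $a\leq j+i$ it has
$$E^2_{a,m}=\pi_a\tilde H_m(BV_\bullet).$$
The image of $H_tK_i\to H_tK_{i+1}$ is filtered with quotients $E^\infty_{a,\,j+t-a}$ for $j\leq a\leq j+i$. In this range $a<2j$ and $j+t-a\in[t-s,t]$. If this interval does not meet $\mathcal{D}$, all the quotients vanish by Lemma \ref{derived}.
\end{proof}

\section{Proof of Theorem \ref{main}}\label{s6}

Give $B$ a minimal CW structure, and let $\mu(N)$ be the length of the restriction of $\iota$ to $B^{(N)}$. We bound $\lambda$ in terms of $\mu$, and then $\mu$ in terms of $\lambda$ in a much lower degree. The letter $C$ stands for constants which depend only on $p$.

\begin{prop}\label{step1}
For $n\geq2$ we have $\lambda(n)\leq C(\log n)^2\,\mu((2p+1)n)$.
\end{prop}

\begin{proof}
Let $k\geq1$ be minimal with $e_{k-1}>n$. Then $p^k\leq pn$, so $c=2(p^k-1)-k$ satisfies $0<c\leq2pn$. Put $V=(\Z/p)^k$ and $N=(2p+1)n$. By Theorem \ref{steinberg} and Lemma \ref{free}(1), the inclusion $H^{(n)}\to H$ factors through $\Sigma^{-c}L(k)$. Its $c$-fold suspension is therefore a composite
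$$\Sigma^cH^{(n)}\stackrel{\psi}\To\Sigma^\infty BV\stackrel{z}\To\Sigma^cH.$$
By \eqref{sumsmash} it suffices to bound $\ell(z\psi)$ when $z\in H^cBV$ is replaced by an arbitrary monomial of degree $c$ in the standard generators.

Let $y_1,\dots,y_k\in H^1BV$ be the pull-backs of $\iota$ along the projections. The classes $y_a^{2^i}$ for $p=2$, and the classes $y_a$ and $(\beta y_a)^{p^i}$ for $p$ odd, all have the form $\theta y_a$ with $\theta\in A$. Expanding exponents in base $p$, we write the monomial $z$ as a cup product of $m$ such classes, where
$$m\leq k\bigl(1+(p-1)(1+\log_pc)\bigr)\leq C(\log n)^2.$$
So $z$ factors as
$$\Sigma^\infty BV\To B^{\wedge m}\stackrel{\iota^{\wedge m}}\To(\Sigma H)^{\wedge m}\To\Sigma^cH.$$
The source of $\psi$ has dimension $\leq N$, so its map to $B^{\wedge m}$ factors through $(B^{(N)})^{\wedge m}$. By \eqref{sumsmash} we conclude that $\ell(z\psi)\leq m\,\mu(N)$.
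\end{proof}

\begin{lem}\label{band}
Let $W$ be a finite spectrum with cells of dimensions in $[t,t+s]$. For $u\geq0$ and $w>s$, the inclusion
$$W\wedge H^{(u)}\To W\wedge H^{(u+w)}$$
has length at most $\lambda(u+w)$.
\end{lem}

\begin{proof}
The source has dimension $\leq t+u+w-1$, and the cofiber of $W\wedge H^{(u+w)}\to W\wedge H$ is $(t+u+w+1)$-connective. By Lemma \ref{range} we may replace the target by $W\wedge H$. This is a finite wedge of spectra $\Sigma^iH$ with $i\geq t$. Each component of the map has length $\leq\lambda(u+w)$ by Proposition \ref{dual}(2), and \eqref{sumsmash} finishes the proof.
\end{proof}

\begin{prop}\label{step2}
For $N\geq2$ we have $\mu(N)\leq C\log N\cdot\lambda\bigl(CN^{2/3}(\log N)^2\bigr)$.
\end{prop}

\begin{proof}
We first fix the parameters. Let $d\geq0$ be the integer with $p^d\leq N^{1/3}<p^{d+1}$, and let $b$ be the number of elements of $\mathcal{D}\cap[1,N]$. Put
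$$r=\lfloor2N^{2/3}\rfloor+1,\qquad s=br,\qquad w=\max\{s+1,\,p^{2d+4}\}.$$
Since $e_d-1\geq e_d/2\geq p^{d+1}/2$, we have $N<r(e_d-1)$. Moreover $b\leq C\log N$ and $2bw\leq CN^{2/3}(\log N)^2$. So it is enough to prove that
\begin{equation}\label{goal}
\mu(N)\leq b\,\lambda(2bw).
\end{equation}

Next we partition the set $\{1,\dots,N\}$. Since $1\in\mathcal{D}$, it is the disjoint union of $b$ intervals, each of which starts at an element $\delta\in\mathcal{D}$ and contains no other element of $\mathcal{D}$. We cut each of them into a \emph{band}, consisting of its elements $\leq\delta+s$, and a \emph{gap}, consisting of the remaining ones. Empty gaps are discarded. Every $t$ in a gap satisfies $[t-s,t]\cap\mathcal{D}=\emptyset$. We list the bands and gaps from top to bottom as
$$I_a=(t_{a+1},t_a],\qquad 0\leq a<c,\qquad N=t_0>t_1>\cdots>t_c=0.$$
There are $b$ bands and at most $b$ gaps, so $c\leq2b$.

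Take the spectra $K_0,\dots,K_s$ of Proposition \ref{tower}. Give them minimal CW structures and make the maps $K_i\to K_{i+1}$ cellular. For $0\leq a\leq c$ let $i_a$ be $r$ times the number of gaps among $I_0,\dots,I_{a-1}$. Then $i_a\leq s$, and we can define finite spectra
$$X_a(t)=K_{i_a}^{(t)}\wedge H^{(aw)}.$$
The maps between the $K_i$ and the inclusions of the skeleta of $H$ induce maps $X_a(t)\to X_{a+1}(t)$ which are compatible for varying $t$. Let
$$\varphi_a\colon X_a(t_a)/X_a(t_{a+1})\To X_{a+1}(t_a)/X_{a+1}(t_{a+1})$$
be the induced map. If we write $W_i=K_i^{(t_a)}/K_i^{(t_{a+1})}$, then $\varphi_a$ is the smash product of $W_{i_a}\to W_{i_{a+1}}$ with the inclusion $H^{(aw)}\to H^{(aw+w)}$.

Suppose that $I_a$ is a band. Then $i_{a+1}=i_a$, and the cells of $W_{i_a}$ lie in at most $s+1$ consecutive dimensions. By Lemma \ref{band}, $\ell(\varphi_a)\leq\lambda(2bw)$.

Suppose that $I_a$ is a gap. Then $i_{a+1}=i_a+r$. By minimality, $H_*W_i$ is the part of $H_*K_i$ in the degrees belonging to $I_a$. Hence every map $W_i\to W_{i+1}$ is zero on homology, by Proposition \ref{tower}. Corollary \ref{gap} shows that $\varphi_a=0$.

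Now let $\psi_a$ be the composite $X_a(t_a)\to X_c(t_a)$. We have $\psi_c=0$, because the spectra $K_i$ are $1$-connective. For $a<c$ we apply Lemma \ref{extension} to the diagram
$$\xymatrix@R=18pt{X_a(t_{a+1})\ar[r]\ar[d]&X_a(t_a)\ar[r]\ar[d]&X_a(t_a)/X_a(t_{a+1})\ar[d]^{\varphi_a}\\
X_{a+1}(t_{a+1})\ar[r]\ar[d]_{\psi_{a+1}}&X_{a+1}(t_a)\ar[r]\ar[d]&X_{a+1}(t_a)/X_{a+1}(t_{a+1})\ar[d]\\
X_c(t_{a+1})\ar[r]&X_c(t_a)\ar[r]&X_c(t_a)/X_c(t_{a+1})}$$
and obtain $\ell(\psi_a)\leq\ell(\varphi_a)+\ell(\psi_{a+1})$. Summing over $a$ gives $\ell(\psi_0)\leq b\,\lambda(2bw)$.

Finally, $X_0(N)=B^{(N)}$, and the composite
$$B^{(N)}\stackrel{\psi_0}\To K_{i_c}^{(N)}\wedge H^{(cw)}\To\Sigma H\wedge H\To\Sigma H$$
is the restriction of $\iota$. This proves \eqref{goal}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Propositions \ref{step1} and \ref{step2} together give
$$\lambda(n)\leq C(\log n)^3\,\lambda\bigl(Cn^{2/3}(\log n)^2\bigr),\qquad n\geq2.$$
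Fix $\alpha>3$ and $2/3<\gamma<1$. Then there is an $n_1\geq3$ such that
$$\lambda(x)\leq(\log x)^\alpha\,\lambda(x^\gamma)\qquad\text{for all real }x\geq n_1.$$
Start with $x=n\geq n_1$ and apply this inequality until the argument drops below $n_1$. This takes at most $1+\log\log n/\log(1/\gamma)$ steps, and each step contributes a factor $\leq(\log n)^\alpha$. Hence
$$\log\lambda(n)\leq\log\lambda(n_1)+\alpha\log\log n\left(1+\frac{\log\log n}{\log(1/\gamma)}\right).$$
So the upper limit in the statement is at most $\alpha/\log(1/\gamma)$. Let $\alpha$ tend to $3$ and $\gamma$ to $2/3$. The last assertion of the theorem holds because $3/\log(3/2)<7.4$.
\end{proof}

\section{Proof of Theorems \ref{general}, \ref{sphere}, and \ref{lower}}\label{s7}

\begin{proof}[Proof of Theorem \ref{general}]
An element with a decomposition has trivial Hurewicz image by Definition \ref{dec}(2). Conversely, let $Y$ be $c$-connective, where $c=0$ or $1$, and let $x\in\pi_iY$ have trivial Hurewicz image. We may assume that $i\geq0$. We construct a decomposition of order $k=\lambda(i+1)+1$ with no cells of dimension $<c$. This suffices, since $k\leq\kappa(n)$ by Theorem \ref{main}.

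Form the cofiber sequence
$$S^i\stackrel{x}\To Y\To Z\stackrel{\partial}\To S^{i+1}.$$
The spectrum $Z$ is connective, and $\partial$ is surjective on $H_{i+1}$. By Proposition \ref{dual}(3) there is a map $q\colon Q\to Z$ from a $(k-1)$-layer complex such that $\partial q$ is still surjective on $H_{i+1}$. Taking the fiber of $\partial q$ we get a map of cofiber sequences
$$\xymatrix@R=18pt{S^i\ar[r]^{f'}\ar@{=}[d]&P'\ar[r]\ar[d]^{g'}&Q\ar[r]^-{\partial q}\ar[d]^q&S^{i+1}\ar@{=}[d]\\
S^i\ar[r]^x&Y\ar[r]&Z\ar[r]^-\partial&S^{i+1}.}$$
Here $P'$ may be taken to be a $k$-layer complex, $x=g'f'$, and $f'$ is zero on homology.

It remains to adjust the cells. The map $g'$ vanishes on the $(c-1)$-skeleton of $P'$. After collapsing this skeleton we may assume that $P'$ has no cells of dimension $<c$. Let $P$ be the $i$-skeleton of $P'$, let $g$ be the restriction of $g'$, and lift $f'$ to $f\colon S^i\to P$. The mod $p$ cellular cycle of $f$ is a boundary in $P'$. So, after subtracting from $f$ a linear combination of the attaching maps of the $(i+1)$-cells of $P'$, the map $f$ is zero on homology. This does not change $gf=x$. Finally, no cell of $P$ is attached to an $i$-cell. Since $k\geq2$, we can move the $i$-cells of the first layer to the second layer.
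\end{proof}

\begin{proof}[Proof of Theorem \ref{sphere}]
Let $Y$ be the fiber of $S\to H\Z_{(p)}$. It is $1$-connective, and $\pi_iY=\pi_iS$. Under the isomorphism $H_iY\cong H_{i+1}H\Z_{(p)}$, the Hurewicz image of $x\in\pi_iY$ corresponds, up to sign, to the image of the top homology class under the canonical map $S^0\cup_xe^{i+1}\to H\Z_{(p)}$. The $A$-module $H^*H\Z_{(p)}$ is cyclic. So this image is non-zero only if some Steenrod operation connects the two cells of $S^0\cup_xe^{i+1}$. By \cite{Adams,Liu,SY} this happens only in the excluded degrees. In all other degrees Theorem \ref{general} gives a positive decomposition of $x$ in $Y$, and we compose it with $Y\to S$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{lower}]
Suppose that, for every finite connective spectrum $Y$, every element in the kernel of $\pi_nY\to H_nY$ has a decomposition of order $k$. We show that $\lambda(n+1)\leq k+1$. The theorem then follows from Proposition \ref{cube}.

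Let $X$ be a finite connective spectrum with a minimal CW structure, and let $z\in H_{n+1}X$. Lift $z$ to a $\Z_{(p)}$-linear combination of $(n+1)$-cells, and let $x\in\pi_nX^{(n)}$ be the corresponding combination of attaching maps. By minimality $x$ has trivial Hurewicz image. Let $S^n\stackrel{f}\to P\stackrel{g}\to X^{(n)}$ be a decomposition of $x$ of order $k$. The cofiber of $f$ is a $(k+1)$-layer complex, and we have maps
$$P\cup_fe^{n+1}\To X^{(n)}\cup_xe^{n+1}\To X.$$
Since $f$ is zero on homology, the top cell of $P\cup_fe^{n+1}$ is a mod $p$ cycle, and its class maps to $z$. Thus statement (4) of Proposition \ref{dual} holds in degree $n+1$ with $k+1$ layers.
\end{proof}

\end{document}
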